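\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem*{thm-}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Mreg}{\mathcal{M}^{\mathrm{reg}}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\pair}[1]{\langle #1\rangle}
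\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\title{An existence theorem for monopoles of arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Monopoles of any given mass are constructed on every asymptotically conic
3-manifold, with Higgs field vanishing at any $k$ given points and with charge
bounded in terms of $k$ and the second mod 2 Betti number alone. When the ends
are exactly conic, the charge can be taken to grow linearly in $k$. If the
manifold is also a homology ball, every nonconstant rational map is the
scattering data of a monopole, whatever the metric on the compact part.
\end{abstract}
\maketitle

\section*{Introduction}
{\renewcommand{\theequation}{I.\arabic{equation}}

In \cite{Tau}, Taubes showed that the Higgs field of a vortex in the plane can
be made to vanish at any given points. The three-dimensional counterpart of a
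vortex is a {\em magnetic monopole}, an $\SU(2)$ connection $A$ together with a
Higgs field $\Phi$ satisfying the Bogomolny equation
\begin{equation}
	\star F_A = d_A\Phi.
	\label{E:bog}
\end{equation}
Weinberg \cite{Wei} counted $4k$ parameters for monopoles of charge $k$ on
$\R^3$, to be thought of as a position and a phase for each of $k$ particles.
The count is borne out in two ways. Taubes \cite{JT} constructed monopoles with
Higgs zeros near any sufficiently well separated points, and Donaldson
\cite{Don84} and Jarvis \cite{Jar} classified all monopoles on $\R^3$ by
rational maps.

Kottke \cite{Kot1} extended Callias' index theorem to potentials which
degenerate at infinity, and used the extension in \cite{Kot2} to show that on an
arbitrary asymptotically conic 3-manifold $X$ the unframed moduli space has
virtual dimension $4k + b^1(X) - b^2(X) - 1$. An index does not tell us whether
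there are any solutions, or which of the expected parameters can be prescribed.
The equation is not integrable on a general $X$, and the constructions known to
us are perturbative. Floer \cite{Flo} and Ernst \cite{Ern} treated Euclidean
ends, and Oliveira \cite{Oli} glued well separated monopoles of large mass into
asymptotically conic manifolds with $b^2(X) = 0$.

This paper gives an existence theory in which the mass is arbitrary. We
prescribe both Higgs zeros and rational maps, and no separation is required.

Throughout, $X$ is a connected oriented 3-manifold which is {\em asymptotically
conic}: outside a compact set it has the form
\[
	[r_0,\infty)\times\Sigma, \quad g = dr^2 + r^2h_r,
\]
where $\Sigma$ is a closed surface, possibly disconnected, and the metrics $h_r$
are smooth in $x = 1/r$ down to $x = 0$. It is {\em exactly conic} if $h_r = h$
for $r \geq r_0$. A {\em monopole of mass $m > 0$} is a smooth solution of
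\eqref{E:bog} such that $|\Phi| \to m$ at infinity and whose {\em charge}
\[
	\frac{1}{2\pi m}\int_X |d_A\Phi|^2
\]
is finite. Here $|\xi|^2 = -\frac12\tr\xi^2$ on $\g = \mathfrak{su}(2)$.

Suppose $X$ is exactly conic and $\Sigma$ is a sphere. The solutions of
$(\nabla_r - i\Phi)s = 0$ along the rays of the end form a holomorphic bundle
over $\Sigma \cong \CP$. For a monopole of charge $k$, the decaying solutions
form a line subbundle of degree $-k$. We call the monopole {\em regular} if the
bundle is holomorphically trivial, as it always is on $\R^3$. A trivialization
is then fixed by its value at a base point $o \in \{r = r_0\}$, and the
subbundle becomes a rational map $\CP \to \CP$ of degree $k$. This defines
\begin{equation}
	J : \Mreg_k \to \Rat_k.
	\label{E:jarvis}
\end{equation}
The domain consists of the regular monopoles of mass $m$ and charge $k$, modulo
gauge transformations equal to $1$ at $o$, with the topology of smooth
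convergence on compact sets. On $\R^3$, with $o$ at the origin, $J$ is Jarvis'
bijection.

\begin{thm-}
Let $X$ be an asymptotically conic 3-manifold with $e$ ends, set
$b = \dim H_2(X;\F)$, and let $m > 0$ and $k \geq 1$.
\begin{enumerate}[{\normalfont (a)}]
\item Any $k$ points of $X$ are zeros of the Higgs field of a monopole of mass
$m$ and charge at most $\kappa(k + b)$. The function
$\kappa : \mathbb{N} \to \mathbb{N}$ is universal: it does not depend on the
manifold, the metric, the mass or the points.
\item If $X$ is exactly conic, such a monopole can be found with charge at most
$\frac32 ek + C$, where $C$ depends only on $(X,g)$ and $m$. On $\R^3$ it can be
found with charge at most $(3k-1)/2$.
\item If $X$ is exactly conic and has the mod 2 homology of a point, then the
map \eqref{E:jarvis} is proper and surjective.
\end{enumerate}
\end{thm-}

In particular, every asymptotically conic 3-manifold carries nontrivial
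monopoles of every mass, with charge bounded by its topology. Part (c) applies
to every compactly supported perturbation of the Euclidean metric, however
large, and to the connected sum of $\R^3$ with any homology sphere. On these
manifolds it gives monopoles of every charge and every mass.

Widely separated points of $\R^3$ require charge at least $k$, so the order of
growth in (b) is optimal, although we do not determine the best constant. The
function $\kappa$ in (a) is not made explicit. We do not claim that the Higgs
field has no further zeros, or that $J$ is injective.

The method is suggested by the formal limit $m \to 0$ on a Euclidean ball. In
this limit $A$ is trivial and $\Phi/m$ is harmonic. Take the boundary value of
$\Phi/m$ to be a rational map $S^2 \to S^2 \subset \g$. For maps of degree one,
placing a zero at a given point is the balancing problem solved by Hersch
\cite{Her}. Placing $k$ zeros is a problem of Borsuk--Ulam type, for an
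$\mathrm{SO}(3)$-equivariant map from a space of rational maps to $\g^k$.

For positive mass and a general compact manifold $\Omega$, we use the gauge
invariant form of this boundary condition: on $\pa\Omega$ we require that
$|\Phi| = m$, and that the $im$ eigenline $\ell$ of $\Phi$ be holomorphic with
respect to $A$. Stokes' theorem and the Chern--Weil formula then give
\begin{equation}
	\int_\Omega|d_A\Phi|^2 = \int_{\pa\Omega}\pair{F_A,\Phi} \leq -2\pi m\deg\ell.
	\label{E:intro_energy}
\end{equation}
The metric does not appear on the right. This estimate allows the mass to be
deformed to zero, where the solutions can be counted, and it also allows
$\Omega$ to exhaust $X$. At mass zero the solutions are flat connections. They
may form a complicated set, but after a few holonomies are fixed, only the
trivial connection is invariant under the Klein four-group in $\mathrm{SO}(3)$,
and the count localizes there.

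In \S\ref{S:bkg} we collect the facts we need about monopoles, holomorphic
bundles on surfaces and radial scattering. In \S\ref{S:bvp} we set up the
boundary value problem, prove compactness and compute its degree. Parts (c), (b)
and (a) are proved in \S\ref{S:exist}, as Theorems~\ref{T:ball}, \ref{T:conic}
and \ref{T:general}. The topological input is in Appendix~\ref{S:top}.

Several of the ideas come from elsewhere. Boundary value problems on integrable
backgrounds were solved by Donaldson \cite{Don92} for instantons and by Norbury
\cite{Nor} for monopoles, and our use of the maximum principle on the end
follows \cite{Don92,Jar}. The passage from a gauge theoretic equation to
equivariant stable homotopy follows Bauer and Furuta \cite{BF}. The use of the
Segal conjecture as a Borsuk--Ulam theorem is due to Bartsch \cite{Bar}.
}

\section{Technical Background} \label{S:bkg}

\subsection{Monopoles} \label{S:monopoles}
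Every $\SU(2)$ bundle over a 3-manifold is trivial. We write $E$ for the trivial
bundle with fiber $\C^2$ and identify a connection with its connection form. The
{\em energy} of a solution of \eqref{E:bog} is $\int|d_A\Phi|^2$. We set
$\Sigma_R = \{r = R\}$ and denote by $X_R$ the compact region that it bounds.
Laplacians are nonpositive.

By the Bianchi identity, a solution satisfies
\begin{equation}
	d_A^*d_A\Phi = 0, \quad \Delta|\Phi|^2 = 2|d_A\Phi|^2 = 2|F_A|^2.
	\label{E:subharmonic}
\end{equation}
Thus $|\Phi|$ obeys the maximum principle. If $|\Phi| \leq m$, integrating
against a cutoff function bounds the local energy by a multiple of $m^2$.
Uhlenbeck's theorem \cite{Uhl} and elliptic regularity then give the usual {\em
interior estimates}: solutions with $|\Phi| \leq m$ are precompact in
$C^\infty_{\mathrm{loc}}$ modulo gauge. Since $X$ has bounded geometry, there is
a constant $C_0$ depending only on $(X,g)$ and $m$ such that
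\begin{equation}
	|F_A| = |d_A\Phi| \leq C_0
	\label{E:curv_bound}
\end{equation}
at the center of any unit ball in $X$ on which such a solution is defined.

\begin{lem} \label{L:exhaust}
Let $(A_j,\Phi_j)$ be solutions with $|\Phi_j| \leq m$ and energy at most
$2\pi mK$. Suppose either that they are monopoles of mass $m$ on $X$, or that
they are defined on the interior of $X_{R_j}$, where $R_j \to \infty$, with
$m - |\Phi_j| \in H^1_0(X_{R_j})$. Then a subsequence converges, modulo gauge,
to a monopole of mass $m$ and charge at most $K$.
\end{lem}
\begin{proof}
A limit $(A,\Phi)$ exists by the interior estimates and satisfies the same
energy bound. Kato's inequality and the Sobolev inequality on $X$ bound
$m - |\Phi_j|$ in $L^6$, so $m - |\Phi| \in L^6(X)$. This function is Lipschitz
by \eqref{E:curv_bound}, and therefore tends to zero at infinity.
\end{proof}

If $X$ has one end, the charge of a monopole is an integer $k$, and the
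$i|\Phi|$ eigenline of $\Phi$ has degree $-k$ over $\Sigma_R$ for large $R$.
This is the standard energy formula; see \cite{JT,Fad}.

\subsection{Holomorphic bundles on surfaces} \label{S:surfaces}
Let $\Sigma$ be a closed Riemann surface and $a \in L^3(\Sigma;T^*\Sigma\otimes\g)$
a connection. The operator $\db_a$ has local holomorphic frames of class
$W^{1,3} \subset C^0$, so it defines a holomorphic bundle $E_a$ with trivial
determinant. If $a_j \to a$ in $L^3$, then any $L^2$-bounded sequence of
$a_j$-holomorphic sections of an associated bundle has a subsequence converging
in $W^{1,3}$. This follows from the elliptic estimate for $\db$ and the
compactness of the inclusion $W^{1,3} \subset C^0$.

For $\varphi \in H^1\cap L^\infty(\Sigma;\g)$ we define the {\em flux}
\[
	I(a,\varphi) = \int_\Sigma \pair{a\wedge d\varphi} + \pair{a\wedge a,\varphi},
\]
which equals $\int_\Sigma\pair{F_a,\varphi}$ if $a$ is smooth. Let $L$ be a
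Hermitian holomorphic line bundle. For a section $s$ of
$\Hom(\C^N,E)\otimes L$ and $\e \geq 0$, set
\[
	\nu_\e(s) = i\,\frac{2ss^* - |s|^2}{|s|^2 + \e} \in \g,
\]
where $|s|$ is the Hilbert--Schmidt norm. When $\e = 0$ we require $s$ to be
nowhere zero. Always $|\nu_\e(s)| \leq 1$. If $s$ has rank one, with image
$\ell$, then $\nu_0(s)$ is the unit vector $\nu(\ell) \in \g$ acting on $\ell$
by $i$.

\begin{lem} \label{L:flux}
\mbox{}
\begin{enumerate}[{\normalfont (a)}]
\item If $\ell \subset E_a$ is a holomorphic line subbundle, then
$I(a,\nu(\ell)) \leq -2\pi\deg\ell$.
\item If $iF_L \geq 0$ and $\db_as = 0$, then $I(a,\nu_\e(s)) \leq 2\pi\deg L$.
\item Let $a_j \to a$ in $L^3$, let $\e_j \to 0$, and let $s_j \to s$ uniformly,
with $\db_{a_j}s_j = 0$. Suppose $s$ has rank one outside a finite set, so that
it spans a holomorphic line subbundle $\ell \subset E_a$. Then
$\nu_{\e_j}(s_j) \to \nu(\ell)$ almost everywhere, and
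$I(a_j,\nu_{\e_j}(s_j)) \to I(a,\nu(\ell))$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\rho = |s|^2 + \e$. For arbitrary smooth $a$ and $s$, integrating the
exterior derivative of $\rho^{-1}\operatorname{Re}\pair{i\nabla s,s}$ gives
\begin{equation}
	I(a,\nu_\e(s)) = \int_\Sigma\frac{|s|^2}{\rho}\,iF_L - \int_\Sigma q,
	\label{E:chern_weil}
\end{equation}
where $q$ is quadratic in $\nabla s$ with coefficients smooth in $s$. The
identity extends by continuity to $a \in L^3$ and $s \in W^{1,3}$. If
$\db_as = 0$, then $\nabla_2s = i\nabla_1s$ in a holomorphic coordinate
$y_1 + iy_2$, and
\[
	q = 2\rho^{-2}\big(\rho|\nabla_1s|^2 - |\pair{\nabla_1s,s}|^2\big)\,dy_1dy_2 \geq 0.
\]
This proves (b). For (a), take $\e = 0$, $L = \ell^{-1}$, and $s$ the inclusion
of $\ell$.

For (c), write $\varphi_j = \nu_{\e_j}(s_j)$. Pointwise convergence off a finite
set is clear. The form $q$ is the covariant Fubini--Study energy density of the
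map $[s:\sqrt\e]$, and $\nu_\e(s)$ is the composite of this map with a fixed
smooth function on projective space. Hence \eqref{E:chern_weil} gives
\[
	\|d_{a_j}\varphi_j\|_{L^2}^2 \leq C\big(1 + |I(a_j,\varphi_j)|\big)
	\leq C'\big(1 + \|d\varphi_j\|_{L^2}\big).
\]
So $\varphi_j$ is bounded in $H^1$ and converges weakly there to $\nu(\ell)$. It
also converges in every $L^p$ with $p < \infty$, and both terms of $I$ pass to
the limit.
\end{proof}

Suppose now that $\Sigma$ is connected. Fix a point $x_0 \in \Sigma$, a Hermitian
holomorphic line bundle $L'$, and a unit vector in $L'_{x_0}$. Let $\cU(L')$ be
the set of $a \in L^3$ for which $H^1(E_a\otimes L'(-x_0)) = 0$. Equivalently,
$s \mapsto (\db_as,s(x_0))$ is surjective on sections of $E\otimes L'$, so
$\cU(L')$ is open. For $a \in \cU(L')$, let
\begin{equation}
	G_a \in H^0\big(\Hom(\C^2,E_a)\otimes L'\big), \quad G_a(x_0) = 1,
	\label{E:frame}
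\end{equation}
be the solution of least $L^2$ norm. It depends smoothly on $a$ and is
invertible outside a finite set. Under a gauge transformation $u$ it becomes
$uG_au(x_0)^{-1}$.

If $\Sigma = \CP$, then $E_a \cong \cO(d)\oplus\cO(-d)$ for some $d \geq 0$.
Thus $\cU(\cO)$ is the set of $a$ for which $E_a$ is trivial, and in this case
$\det G_a = 1$. The next lemma describes how such frames degenerate. We represent
a rational map of degree $k$ by a nowhere vanishing holomorphic section $v$ of
$\C^2\otimes\cO(k)$, which is unique up to scale.

\begin{lem} \label{L:degen}
Let $\Sigma = \CP$, let $a_j \to a$ in $L^3$, and let $v_j \to v$ represent
rational maps of degree $k$. Suppose $G_j : \Sigma \to \SL(2,\C)$ satisfies
$\db_{a_j}G_j = 0$, with $G_j(x_0)$ bounded and $\|G_j\|_\infty \to \infty$.
Then a subsequence of $G_jv_j/\|G_jv_j\|_\infty$ converges uniformly to a
nonzero holomorphic section of $M\otimes\cO(k)$, where $M \subset E_a$ is a
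holomorphic line subbundle of positive degree.
\end{lem}
\begin{proof}
Pass to a subsequence along which $G_j/\|G_j\|_\infty \to G$ and
$G_jv_j/\|G_jv_j\|_\infty \to s$. Both limits are holomorphic and nonzero. Since
$\det G = 0$, the columns of $G$ span a line subbundle $M$, and $\deg M > 0$
because $G(x_0) = 0$.

If $Gv \not\equiv 0$, then $s$ is a multiple of $Gv$ and we are done. Otherwise
$G$ factors through the quotient $\C^2/\langle v\rangle \cong \cO(k)$. This
gives a nonzero map $\cO(k) \to M$ which vanishes at $x_0$, so $\deg M > k$. The
bundle $(E_a/M)\otimes\cO(k)$ then has negative degree, and the image of $s$ in
it is zero.
\end{proof}

\subsection{Radial scattering} \label{S:scattering}
Let $X$ be exactly conic, and orient $\Sigma$ as the boundary of $X_R$. In an
oriented orthonormal frame $(\pa_r,e_1,e_2)$ on the end, and with $z$ a
holomorphic coordinate on $\Sigma$, equation \eqref{E:bog} reads
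\begin{equation}
	F_{12} = \nabla_r\Phi, \quad [\nabla_r - i\Phi,\nabla_{\bar z}] = 0.
	\label{E:lax}
\end{equation}
Transport by $\nabla_r - i\Phi$ is therefore a holomorphic isomorphism
$E|_{\Sigma_r} \to E|_{\Sigma_{r'}}$. It has determinant one, and its norm is at
most $\exp(m|r - r'|)$ if $|\Phi| \leq m$.

For a monopole, finite energy and the interior estimates show that
$d_A\Phi \to 0$ at infinity. In a radial gauge the equation $\pa_rs = i\Phi s$
thus has a Hermitian coefficient whose eigenvalues tend to $\pm m$ and whose
derivative tends to zero. Such an equation has an exponential dichotomy
\cite{Cop}. There is a line $\ell$ of exponentially decaying solutions, which
approaches the $i|\Phi|$ eigenline uniformly as $r \to \infty$, and all other
solutions are unbounded.

As in \cite{Hit,Jar}, the subbundle $\ell$ is holomorphic. Indeed,
differentiating the equation tangentially and using \eqref{E:curv_bound} shows
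that $\ell$ is differentiable and that $\nabla_{\bar z}s$ decays along with $s$.
By \eqref{E:lax}, $\nabla_{\bar z}s$ solves the same equation, so it lies in
$\ell$.

Let $\Sigma = \CP$ and $o = (r_0,x_0)$. By the energy formula, a monopole of
charge $k$ has $\deg\ell = -k$. If it is regular, there is a unique
$\SL(2,\C)$-valued function $G$ on the end with
\begin{equation}
	(\nabla_r - i\Phi)G = 0, \quad \nabla_{\bar z}G = 0, \quad G(o) = 1,
	\label{E:G}
\end{equation}
and $J(A,\Phi)$ is the rational map $v$ such that $Gv$ spans $\ell$. We give
$\cO(k)$ a metric of constant curvature with respect to $h$, and set
$c = 2\pi k/\mathrm{Area}(h)$.

\begin{lem} \label{L:decay}
Let $(A,\Phi)$ be continuous on $[r_0,R]\times\CP$ and solve \eqref{E:bog} in
the interior. Let $k \geq 1$, and let $s$ be a nowhere vanishing section of
$E\otimes\cO(k)$ with $(\nabla_r - i\Phi)s = \nabla_{\bar z}s = 0$. If
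$\pa_r\log|s| \leq -m'$ on $\Sigma_R$, then
\begin{equation}
	|s| \leq \exp\big(-m'(r - r_0)\big)\,(r/r_0)^c\max_{\Sigma_{r_0}}|s|.
	\label{E:decay}
\end{equation}
\end{lem}
\begin{proof}
Let $\cL = \pa_r^2 + r^{-2}\Delta_h$, and let $\nabla_T$ denote the tangential
derivative. The two equations for $s$ give
\[
	\cL|s|^2 = 4|\Phi s|^2 + 2|\nabla_Ts|^2
	+ 2\pair{i(\nabla_r\Phi - F_{12})s,s} - 2cr^{-2}|s|^2,
\]
and the third term vanishes by \eqref{E:lax}. They also give
$\big|d|s|^2\big|^2 \leq \big(4|\Phi s|^2 + 2|\nabla_Ts|^2\big)|s|^2$. Hence
$\cL\log|s| \geq -cr^{-2}$. The function $w = \log|s| + m'r - c\log r$ therefore
satisfies $\cL w \geq 0$, and $\pa_rw < 0$ on $\Sigma_R$. Its maximum is
attained on $\Sigma_{r_0}$.
\end{proof}

\section{The boundary value problem} \label{S:bvp}

In this section $\Omega$ is a compact connected oriented Riemannian 3-manifold
with nonempty boundary $\Sigma$. We fix a base point $o$ and interior points
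$p_1,\dots,p_k$, allowing $k = 0$, and set
\[
	n = k + \dim H_2(\Omega;\F).
\]
Let $Q \subset \SU(2)$ be the quaternion group of order 8, and let
$\Gamma = Q/\{\pm1\}$. We write $V$ for $\g$ and $W$ for $\C^2$, regarded as
real representations of $Q$. Neither contains a nonzero fixed vector. The
restriction of a connection $A$ to $\Sigma$ is denoted by $a$.

\subsection{The case of zero mass}
Let $\cC$ be the space of pairs $(A,\Phi)$ of class $W^{1,4}$. Let $\cG_o$ be
the group of gauge transformations of class $W^{2,4}$ equal to $1$ at $o$. It
acts freely, and $\cC/\cG_o$ is a Banach manifold on which the constant gauge
transformations in $Q$ act through $\Gamma$.

Choose loops $c_1,\dots,c_l$ based at $o$ which form a basis of
$H_1(\Omega;\F)$. Let $\cB \subset \cC/\cG_o$ be the open set on which the
holonomies around these loops have positive trace, and let $H(A) \in V^l$ be the
collection of their trace-free parts. On $\cB$ we have $H(A) = 0$ if and only if
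all $l$ holonomies are trivial. Consider the $\Gamma$-equivariant section
\[
	\sigma_0(A,\Phi) = \big(\star F_A - d_A\Phi,\ \Phi|_\Sigma,\ H(A),\
	\Phi(p_1),\dots,\Phi(p_k)\big)
\]
of the associated Banach bundle over $\cB$. Its first two components take values
in $L^4(\Omega)$ and $W^{3/4,4}(\Sigma)$.

\begin{lem} \label{L:zero_mass}
The section $\sigma_0$ is Fredholm of index $-3n$. Its only $\Gamma$-fixed zero
is the trivial pair $\theta$. The kernel and cokernel of $d\sigma_0$ at $\theta$
are sums of copies of $V$, and its equivariant index there is $-nV$.
\end{lem}
\begin{proof}
After gauge fixing, the derivative of the first two components differs by a
compact operator from the boundary value problem
\[
	\cD_A(\alpha,\phi) = (\star d_A\alpha - d_A\phi,\ d_A^*\alpha),
	\quad \alpha_{\mathrm{normal}} = \phi = 0\ \text{on}\ \Sigma.
\]
Identify $\phi$ with a 3-form. Up to signs and Hodge stars, $\cD_A$ is then
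$d + d^*$ from odd to even forms, with absolute boundary conditions, twisted by
the adjoint bundle. It is therefore elliptic. The Lie algebra of $\cG_o$ has
complement $V$ in that of the full gauge group, and parallel transport from $o$
identifies the adjoint bundle at each $p_i$ with $V$. Hence
\begin{equation}
	\ind d\sigma_0 = \ind\cD_A + (1 - l - k)V.
	\label{E:index}
\end{equation}
This holds for equivariant index bundles over compact invariant sets. At
$\theta$ the derivative is a scalar operator tensored with $V$, and
$\ind\cD_\theta = -\chi(\Omega)V$. Since
$\chi(\Omega) = 1 - l + \dim H_2(\Omega;\F)$, the index is as stated.

At a zero of $\sigma_0$ the maximum principle gives $\Phi = 0$, so $A$ is flat.
If the zero is fixed by $\Gamma$, its holonomy commutes with $Q$ and so takes
values in $\{\pm1\}$. The holonomy is trivial on a basis of $H_1(\Omega;\F)$,
and is therefore trivial.
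\end{proof}

\subsection{Compactness}
Suppose $(A,\Phi) \in \cC$ solves \eqref{E:bog} with $\Phi|_\Sigma = t\varphi$,
where $t \geq 0$, $\varphi \in W^{1,3}(\Sigma)$ and $|\varphi| \leq 1$. By the
maximum principle and Stokes' theorem,
\begin{equation}
	|\Phi| \leq t, \quad
	\int_\Omega|d_A\Phi|^2 = \int_\Omega\pair{F_A\wedge d_A\Phi} = t\,I(a,\varphi).
	\label{E:energy}
\end{equation}
In particular $I(a,\varphi) \geq 0$. This remains true when $t = 0$, since $A$
is then flat and $I(a,\cdot) = 0$.

\begin{prop} \label{P:compact}
Let $(A_j,\Phi_j,t_j,\varphi_j)$ be as above, with $t_j$ and $I(a_j,\varphi_j)$
bounded.
\begin{enumerate}[{\normalfont (a)}]
\item After passing to a subsequence and applying elements of $\cG_o$, the $a_j$
converge in $L^3(\Sigma)$.
\item Suppose that whenever this has been done, the $\varphi_j$ have a
subsequence converging in $W^{1,3}(\Sigma)$. Then $(A_j,\Phi_j)$ has a
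subsequence converging in $\cC/\cG_o$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{E:energy} the curvatures are bounded in $L^2$. Uhlenbeck's weak
compactness theorem \cite[Theorem~A]{Weh} provides gauges in which $A_j$ is
bounded in $H^1$. The gauge transformations may be taken in $\cG_o$, after
smoothing them and multiplying by constants. The trace map
$H^1(\Omega) \to L^3(\Sigma)$ is compact, which proves (a).

For (b), write the first equation in \eqref{E:subharmonic} as
\begin{equation}
	d^*d\Phi_j = -d^*[A_j,\Phi_j] + A_j\cdot d_{A_j}\Phi_j,
	\label{E:bootstrap}
\end{equation}
where the last term is bilinear. In the gauges just chosen, $A_j$ is bounded in
$L^6$ and $\Phi_j$ in $L^\infty$. The first term on the right is therefore
bounded in $W^{-1,6}$, and the second in $L^{3/2} \subset W^{-1,3}$. Along a
subsequence, the boundary values are bounded in
$W^{1,3}(\Sigma) \subset W^{3/4,4}(\Sigma)$. The estimates for the Dirichlet
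problem bound $\Phi_j$ in $W^{1,3}$. The second term is then bounded in
$L^2 \subset W^{-1,4}$, so $\Phi_j$ is bounded in $W^{1,4}$ and $F_{A_j}$ in
$L^4$.

Now apply weak compactness with exponent 4, followed by the local slice theorem
\cite[Theorem~F]{Weh}. We obtain gauges in which $A_j \to A$ uniformly and
weakly in $W^{1,4}$, with
\[
	d_A^*(A_j - A) = 0, \quad (A_j - A)_{\mathrm{normal}} = 0\ \text{on}\ \Sigma.
\]
In these gauges $\Phi_j$ is still bounded in $W^{1,4}$. Along a further
subsequence, the right side of \eqref{E:bootstrap} converges in $W^{-1,4}$, and
by hypothesis the boundary values converge in $W^{3/4,4}$. Thus $\Phi_j$
converges in $W^{1,4}$, and $dA_j = \star d_{A_j}\Phi_j - A_j\wedge A_j$
converges in $L^4$. Together with the gauge condition, this gives $A_j \to A$ in
$W^{1,4}$.
\end{proof}

We will also need to remove the regularization parameter in $\nu_\e$.

\begin{lem} \label{L:eps}
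Let $(A_j,\Phi_j) \in \cC$ solve \eqref{E:bog} with
$\Phi_j|_\Sigma = m\nu_{\e_j}(s_j)$, where $a_j$, $\e_j$, $s_j$ and $\ell$ are
as in Lemma~\ref{L:flux}(c). Then a subsequence converges on the interior of
$\Omega$, modulo gauge, to a solution with $|\Phi| \leq m$ and
$m - |\Phi| \in H^1_0(\Omega)$, whose energy is at most $-2\pi m\deg\ell$.
\end{lem}
\begin{proof}
Convergence follows from the interior estimates. The energy bound follows from
\eqref{E:energy} and parts (a) and (c) of Lemma~\ref{L:flux}. The functions
$m - |\Phi_j|$ are bounded in $H^1(\Omega)$, and their boundary values tend to
zero in $L^2(\Sigma)$.
\end{proof}

\subsection{The case of positive mass}
Choose a point $x_i$ in each component of $\Sigma$, and an arc from $o$ to $x_i$
parameterized by arclength $\tau$. Let $T_i \in \SL(2,\C)$ be the transport of
$\nabla_\tau - i\Phi$ along this arc. The collection $T = (T_i)$ depends
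smoothly on $(A,\Phi)$, and stays in a compact set as long as $|\Phi| \leq m$. A
gauge transformation $u$ replaces $T_i$ by $u(x_i)T_iu(o)^{-1}$.

Let $Z$ be a closed manifold with a free action of $\Gamma$. Let $\cU$ be a
gauge invariant open set of $L^3$ connections on $\Sigma$ which contains the
trivial connection. Given a smooth map
$(a,T,z) \mapsto \varphi(a,T,z) \in W^{1,3}(\Sigma;\g)$, defined for $a \in \cU$
and $z \in Z$, we consider the problem
\begin{equation}
	\star F_A = d_A\Phi, \quad a \in \cU, \quad \Phi|_\Sigma = t\,\varphi(a,T,z),
	\quad 0 \leq t \leq m,
	\label{E:bvp}
\end{equation}
under the following assumptions:
\begin{enumerate}[{\normalfont (B1)}]
\item $\varphi(u\cdot a,u\cdot T,u(o)z) = u\,\varphi(a,T,z)\,u^{-1}$ for every
gauge transformation $u$ with $u(o) \in Q$.
\item $|\varphi| \leq 1$, and $I(a,\varphi(a,T,z))$ is bounded above.
\item If $(A_j,\Phi_j,z_j,t_j)$ solve \eqref{E:bvp} and $a_j \to a$ in $L^3$,
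then $a \in \cU$.
\end{enumerate}

\begin{thm} \label{T:degree}
Assume {\normalfont (B1)--(B3)}. Suppose that $\dim Z = 3n$ and that $w_3(V)^n$
evaluates nontrivially on $Z/\Gamma$. Then \eqref{E:bvp} has a solution with
$t = m$ and $\Phi(p_1) = \dots = \Phi(p_k) = 0$.
\end{thm}
\begin{proof}
Let $\cB_\cU \subset \cB$ be the open set on which $a \in \cU$. Define
$\sigma_t$ on $\cB_\cU\times Z$ by subtracting $t\varphi(a,T,z)$ from the second
component of $\sigma_0$. The derivative of the new term is compact, since
restriction $W^{1,4}(\Omega) \to L^3(\Sigma)$ is compact. By (B1) and
Lemma~\ref{L:zero_mass}, $\sigma_t$ descends to a smooth Fredholm section of
index zero over $(\cB_\cU\times Z)/\Gamma$.

The zeros for $0 \leq t \leq m$ form a compact set. Indeed,
Proposition~\ref{P:compact} applies to any sequence of them by (B2). Whenever
$a_j$ converges in $L^3$, the limit lies in $\cU$ by (B3). Since the transports
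and the parameters $z_j$ stay in compact sets, the hypothesis of part (b) of the
proposition holds.

The mod 2 count of zeros of $\sigma_t$, defined by a small generic perturbation,
is therefore independent of $t$. At $t = 0$ the section does not depend on $z$.
By Lemma~\ref{L:zero_mass} and Proposition~\ref{P:localize}, the count there is
$\pair{w_3(V)^n,[Z/\Gamma]} = 1$. Hence $\sigma_m$ has a zero.
\end{proof}

\section{The existence theorem} \label{S:exist}

\subsection{The case of a homology ball}
If $X$ has the mod 2 homology of a point, then $\Sigma$ is a single sphere by
Poincar\'e duality.

\begin{thm} \label{T:ball}
Let $X$ be exactly conic with the mod 2 homology of a point. For every $m > 0$
and $k \geq 1$, the map $J : \Mreg_k \to \Rat_k$ is continuous, proper and
surjective.
\end{thm}
\begin{proof}
Fix a rational map $v$ of degree $k$ and a radius $R > r_0$. We apply
Theorem~\ref{T:degree} to $\Omega = X_R$ with no marked points, so that $n = 0$.
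Let $T$ be the transport along the ray from $o$ to $(R,x_0)$, and take
\[
	Z = \Gamma, \quad \cU = \cU(\cO), \quad \varphi(a,T,z) = \nu_0(G_aTzv).
\]
The sign ambiguity in $zv$ does not affect $\varphi$. Condition (B1) follows
from the transformation rules for $G_a$ and $T$, and (B2) from
Lemma~\ref{L:flux}(b).

For (B3), consider solutions with $a_j \to a$, and let $G_j$ be the
corresponding frames $G_{a_j}T$. If a subsequence of $G_j$ is bounded, it has a
limit which trivializes $E_a$. Otherwise Lemma~\ref{L:degen} and
Lemma~\ref{L:flux} show that along a subsequence
\[
	I(a_j,\varphi_j) \to I(a,\nu(M)) \leq -2\pi\deg M < 0.
\]
This contradicts the nonnegativity of the flux, so (B3) holds.

We obtain a solution on $X_R$, and after a constant gauge transformation we may
assume $z = 1$. It has energy at most $2\pi mk$, and $|\Phi| = m$ on $\Sigma_R$.
Transporting $G_aT$ inward gives a solution $G$ of \eqref{E:G}. Here transport
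from $\Sigma_R$ is holomorphic because $A$ and $\Phi$ are continuous up to the
boundary, so the $\db$-equation for the transport persists at $r = R$ in the
sense of distributions. The section $s = Gv$ satisfies $i\Phi s = -ms$ on
$\Sigma_R$. By Lemma~\ref{L:decay},
\begin{equation}
	|Gv| \leq \exp\big(-m(r - r_0)\big)\,(r/r_0)^c\max_{\Sigma_{r_0}}|Gv|.
	\label{E:uniform_decay}
\end{equation}
The same estimate holds for any regular monopole with rational map $v$. In that
case $\pa_r\log|Gv| \to -m$ uniformly, so we may apply Lemma~\ref{L:decay} with
any $m' < m$ and all large $R$, and then let $m' \to m$.

Now let $v_j \to v$ in $\Rat_k$. Let $(A_j,\Phi_j)$ be either solutions
constructed from $v_j$ as above, with $R_j \to \infty$, or regular monopoles
with rational maps $v_j$. By Lemma~\ref{L:exhaust} we may assume that they
converge, in gauges fixed at $o$, to a monopole $(A,\Phi)$ of mass $m$. Let
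$\ell$ be its line of decaying solutions, and let $G_j$ now denote the frames
\eqref{E:G}.

We claim that $G_j$ is bounded on $\Sigma_{r_0}$. If not, Lemma~\ref{L:degen}
shows that a subsequence of normalized sections $G_jv_j$ converges on
$\Sigma_{r_0}$ to a section spanning a subbundle $M$ of positive degree. By
transport, these sections converge on compact subsets of the end, and the limit
decays by \eqref{E:uniform_decay}. Thus $M = \ell$. This is impossible, since
$\deg\ell$ is minus the charge.

A subsequence of $G_j$ therefore converges to a solution $G$ of \eqref{E:G}, so
$(A,\Phi)$ is regular. By \eqref{E:uniform_decay}, $Gv$ spans $\ell$. Hence
$(A,\Phi)$ has charge $k$ and $J(A,\Phi) = v$. The first kind of sequence proves
surjectivity, and the second proves properness.

Finally, suppose a sequence converges in $\Mreg_k$. The frames $G_j$ then
converge to the frame $G$ of the limit. Let $v$ be any limit point of the
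normalized sections $v_j$. By \eqref{E:uniform_decay}, $Gv$ is a nonzero section
of the trivial bundle $\ell\otimes\cO(k)$. So $v$ represents the rational map of
the limit, and $J$ is continuous.
\end{proof}

\subsection{The case of exactly conic ends}
To prescribe zeros we let the rational map vary in a family in which its degree
may drop. The argument of Lemma~\ref{L:degen} is then unavailable. We use
instead the fact that, on an exactly conic end, the holomorphic type of the
boundary bundle is controlled by the mass alone.

\begin{thm} \label{T:conic}
Let $X$ be exactly conic with $e$ ends, and let $m > 0$. There is a constant $C$
such that any $k \geq 1$ points of $X$ are zeros of the Higgs field of a
monopole of mass $m$ and charge at most $\frac32ek + C$. For $X = \R^3$ one may
take $C = -\frac12$.
\end{thm}
\begin{proof}
Let $\Sigma^1,\dots,\Sigma^e$ be the components of $\Sigma$, with genera
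$\gamma_1,\dots,\gamma_e$. Take $\Omega = X_R$, where $R > r_0 + 1$ is so large
that the points lie in the interior. Thus $n = k + b$. All auxiliary line
bundles will have nonnegative degree and constant curvature.

Consider a solution on the interior of $X_R$ with $|\Phi| \leq m$. By
Lemma~\ref{L:flux}(a) and \eqref{E:curv_bound}, a holomorphic line subbundle of
$E$ over a component of $\Sigma_{r_0}$ has degree at most
\[
	D = C_0\,\mathrm{Area}(\Sigma_{r_0})/2\pi.
\]
Choose a line bundle $L'_i$ on $\Sigma^i$ of degree
$d'_i = 2\gamma_i + \lfloor D\rfloor$. By Serre duality, nonvanishing of
$H^1(E\otimes L'_i(-x_i))$ would give a line subbundle of $E$ of degree at least
$d'_i - 2\gamma_i + 1 > D$. So this group vanishes over $\Sigma_{r_0}$.

Let $\cU = \prod_i\cU(L'_i)$. We claim that $\cU$ contains every $L^3$ limit $a$
of boundary connections $a_j$ of solutions in $\cC$ with $|\Phi_j| \leq m$.
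Along a subsequence these solutions converge in the interior, in suitable
gauges. As in the previous proof, transport from $\Sigma_{r_0}$, in those
gauges, to $\Sigma_R$ is a holomorphic isomorphism onto $E_{a_j}$. It has
determinant one and norm at most $\exp(mR)$. A subsequence of these maps
converges to an isomorphism between the limiting bundle on $\Sigma_{r_0}$ and
$E_a$, which proves the claim.

Next choose a line bundle $L_i$ on $\Sigma^i$ of degree
$d_i = 3n - 1 + 2\gamma_i$. Proposition~\ref{P:null} provides a manifold $Z$ as
in Theorem~\ref{T:degree}, together with continuous equivariant maps
\[
	\xi_i : Z \to \mathfrak{sl}(2,\C)\otimes H^0(L_i), \quad
	\xi_i(z) \neq 0, \quad \det\xi_i(z) = 0.
\]
For $\e > 0$ let $\xi_i^\e$ be a smooth equivariant map into the same vector
space, uniformly within $\e$ of $\xi_i$. With $G_a$ as in \eqref{E:frame}, set
\[
	\varphi(a,T,z) = \nu_\e\big(G_aT_i\,\xi_i^\e(z)\big) \quad\text{on}\ \Sigma^i.
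\]
The argument of $\nu_\e$ is a holomorphic section $s$ of
$\Hom(\C^2,E_a)\otimes L'_i\otimes L_i$, so (B2) holds by
Lemma~\ref{L:flux}(b). Under the transformation in (B1) it becomes
$u\,s\,u(o)^{-1}$, so (B1) holds. The claim above gives (B3).

Theorem~\ref{T:degree} now gives, for each $\e$, a solution vanishing at the $k$
points. Let $\e \to 0$. By Proposition~\ref{P:compact}(a) and the claim, we may
assume that $(a,T,z)$ converges, with limiting connection in $\cU$. The sections
$s$ then converge uniformly to $G_aT_i\xi_i(z)$. This has rank one outside a
finite set, and spans a line subbundle $\ell_i$.

To estimate the degree of $\ell_i$, let $\ell_i^0 \subset \C^2$ be the line
bundle spanned by the image of $\xi_i(z)$. Being nilpotent, $\xi_i(z)$ induces a
nonzero map $(\ell_i^0)^{-1} \cong \C^2/\ell_i^0 \to \ell_i^0\otimes L_i$, so
$\deg\ell_i^0 \geq -d_i/2$. Also, $G_aT_i$ gives a nonzero map
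$\ell_i^0 \to \ell_i\otimes L'_i$. Hence
\[
	-\sum_i\deg\ell_i \leq K := \sum_i\big(\tfrac12d_i + d'_i\big)
	= \tfrac32e(k + b) + \sum_i\big(3\gamma_i + \lfloor D\rfloor - \tfrac12\big).
\]
By Lemma~\ref{L:eps} there is a solution on the interior of $X_R$ which vanishes
at the $k$ points, has energy at most $2\pi mK$, and satisfies
$m - |\Phi| \in H^1_0$. Since $K$ is independent of $R$, Lemma~\ref{L:exhaust}
gives the required monopole.

On $\R^3$ the radius $r_0$ can be taken so small that $D < 1$. Then
$K = (3k - 1)/2$.
\end{proof}

\begin{rmk}
On $\R^3$, $k$ points which are sufficiently far apart require charge at least
$k$. Otherwise there would be monopoles of charge less than $k$ with $k$ zeros
whose mutual distances tend to infinity. Centering at each zero in turn and
applying Lemma~\ref{L:exhaust} would give $k$ limiting monopoles of mass $m$.
Each has a zero, and hence charge at least one. This contradicts the bound on
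the total energy.
\end{rmk}

\subsection{The general case}
On a general end the commutation relation \eqref{E:lax} fails, and we have no
control over the boundary bundle. We therefore make the holomorphic section
itself an unknown. Let $\kappa$ be the function in Proposition~\ref{P:segal}.

\begin{prop} \label{P:sphere}
Let $\Omega$, $p_1,\dots,p_k$ and $n$ be as in \S\ref{S:bvp}, and suppose that
$\pa\Omega$ is a sphere. For every $m > 0$ there is a solution of \eqref{E:bog}
on the interior of $\Omega$ with energy at most $2\pi m\kappa(n)$, such that
$|\Phi| \leq m$, $m - |\Phi| \in H^1_0(\Omega)$, and $\Phi(p_i) = 0$ for all
$i$.
\end{prop}
\begin{proof}
Write $\kappa = \kappa(n)$, let $L = \cO(\kappa)$ with constant curvature, and
fix $\e > 0$. Consider triples $(A,\Phi,s)$ modulo $\cG_o$, where
$[A,\Phi] \in \cB$ and $s \in W^{1,4}(\Sigma;E\otimes L)$. Define a
$Q$-equivariant section $\sigma$ over this space by subtracting $m\nu_\e(s)$
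from the second component of $\sigma_0$ and adjoining the component $\db_as$.
Its derivative differs from $d\sigma_0\oplus\db_a$ by a compact operator.

The zeros with $\|s\|_{L^2} \leq 1$ form a compact set $B$. This follows from
Lemma~\ref{L:flux}(b), Proposition~\ref{P:compact} and the compactness of
holomorphic sections. The element $-1 \in Q$ acts by $s \mapsto -s$, so a
$Q$-fixed zero has $s = 0$. By Lemma~\ref{L:zero_mass}, the only such zero is
$(\theta,0)$. The kernel and cokernel of $d\sigma$ there are sums of copies of
$V$ and $W$.

We next show that
\begin{equation}
	\ind d\sigma = (\kappa + 1)W - nV \quad\text{in}\ KO_Q(B).
	\label{E:index_bundle}
\end{equation}
Let $\mathbb{E} \to B\times\Omega$ be the universal bundle. Its restriction to
$B\times\{o\}$ is the trivial bundle $W$. The untwisted elliptic problems $\cD$
and $\db_L$ define classes in $KO_0(\Omega)$ and $K_0(\Omega)$. The index
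bundles of $\cD_A$ and $\db_a$ are the slant products of these classes with the
adjoint bundle of $\mathbb{E}$ and with $\mathbb{E}$, respectively \cite{Kas}.

Now $\Omega$ has the homotopy type of a connected 2-complex, and the coefficient
groups $KO_{-1}$ and $KO_{-2}$ vanish. Hence $KO_0(\Omega) = \Z[o]$, and
$[\cD] = -\chi(\Omega)[o]$. Similarly
$K_0(\Omega) = \Z[o]\oplus H_2(\Omega;\Z)$. The second component of $[\db_L]$ is
$[\Sigma] = 0$, so $[\db_L] = (\kappa + 1)[o]$. The two index bundles are thus
$-\chi(\Omega)V$ and $(\kappa + 1)W$, and \eqref{E:index_bundle} follows from
\eqref{E:index}.

If no zero had $\|s\|_{L^2} = 1$, the restriction of $\sigma$ to the open set
$\|s\|_{L^2} < 1$ would have compact zero set. This would contradict
Proposition~\ref{P:segal}. So for every $\e$ there is a zero with
$\|s\|_{L^2} = 1$.

Let $\e \to 0$. By Proposition~\ref{P:compact}(a), we may assume that the
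boundary connections converge in $L^3$ and that the sections converge uniformly.
The limit is a nonzero holomorphic section of $E_a\otimes\cO(\kappa)$, which
spans a line subbundle of degree at least $-\kappa$. Lemma~\ref{L:eps} completes
the proof.
\end{proof}

The bound in this proposition is independent of the metric. We exploit this by
capping off the ends of $X$ with a region on which the metric is very large.

\begin{thm} \label{T:general}
Let $X$ be asymptotically conic and let $m > 0$. Any $k$ points of $X$ are zeros
of the Higgs field of a monopole of mass $m$ and charge at most $\kappa(k + b)$.
\end{thm}
\begin{proof}
Take $R$ so large that the points lie in the interior of $X_R$. Let $e$ be the
number of components of $\Sigma_R$, and $\gamma$ their total genus. The kernel
of $H_1(\Sigma_R;\F) \to H_1(X_R;\F)$ is a Lagrangian subspace. From a standard
symplectic basis of simple closed curves, we can therefore select one curve in
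each pair so that the selected curves span a complement of this kernel. Fill in
each component of $\Sigma_R$ with a handlebody in which the selected curves
bound discs, and take the connected sum of these handlebodies. We obtain a
closed oriented manifold $Y = X_R\cup H$, with $H$ connected.

With coefficients in $\F$, the map $H_1(\Sigma_R) \to H_1(X_R)\oplus H_1(H)$ is
injective by construction. Since $\chi(X_R) = e - \gamma$, we have
$\dim H_1(X_R) = b + 1 - e + \gamma$. The Mayer--Vietoris sequence gives
\[
	\dim H_1(Y) = (b + 1 - e + \gamma) + \gamma - 2\gamma + (e - 1) = b.
\]
Let $\Omega$ be $Y$ with an open ball removed from the interior of $H$. Then
$\pa\Omega$ is a sphere, and $\dim H_2(\Omega;\F) = b$ by duality.

Extend $g|_{X_R}$ to a metric $\hat g$ on $\Omega$. Choose a smooth function
$\psi$ which vanishes on $X_R$ and is positive elsewhere. Apply
Proposition~\ref{P:sphere} to the metrics $(1 + j\psi)^2\hat g$, to obtain
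solutions $(A_j,\Phi_j)$. By Kato's inequality, the functions
$f_j = m - |\Phi_j| \in H^1_0(\Omega)$ satisfy
\[
	\int_\Omega(1 + j\psi)\,|df_j|^2_{\hat g}\,d\mathrm{Vol}_{\hat g}
	\leq 2\pi m\,\kappa(k + b).
\]
A subsequence converges weakly in $H^1_0(\Omega)$. The limit is constant on the
connected set $\Omega\setminus X_R$ and vanishes on $\pa\Omega$, so it vanishes
on all of $\Omega\setminus X_R$. Its restriction to $X_R$ thus lies in
$H^1_0(X_R)$.

On $X_R$ all these metrics equal $g$. By the interior estimates, a subsequence
of $(A_j,\Phi_j)$ converges on the interior of $X_R$. The limit vanishes at the
$k$ points, has energy at most $2\pi m\kappa(k + b)$, and satisfies
$m - |\Phi| \in H^1_0(X_R)$. Now let $R \to \infty$ and apply
Lemma~\ref{L:exhaust}.
\end{proof}

\appendix
\section{Equivariant topology} \label{S:top}

Homology and cohomology in this appendix have coefficients in $\F$. We have
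$H^*(B\Gamma) = \F[x,y]$. The representation $V$ is the sum of the three
nontrivial characters of $\Gamma$, so $w_3(V) = xy(x + y)$.

\subsection{Finite dimensional reduction and localization}
Let $G$ be $\Gamma$ or $Q$. Let $\sigma$ be a smooth equivariant Fredholm
section, of constant index, over a separable Banach manifold which admits smooth
cutoff functions. Manifolds modeled on $W^{1,4}$ have this property. We call
$\sigma$ {\em pointed} if its zero set is compact and contains exactly one fixed
point $\theta$, and the kernel and cokernel of $d\sigma$ at $\theta$ contain no
nonzero fixed vectors.

By compactness there is a finite dimensional invariant space $U$ of sections
which spans the cokernel of $d\sigma$ at every zero. Near
$\sigma^{-1}(0)\times\{0\}$, the set $\{(p,u) : \sigma(p) = u(p)\}$ is then a
finite dimensional $G$-manifold $N$. The projection $f : N \to U$ has the same
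zeros as $\sigma$, with the same kernels and cokernels. Along the zero set,
\begin{equation}
	TN - U = \ind d\sigma \quad\text{in}\ KO_G.
	\label{E:kuranishi}
\end{equation}

\begin{prop} \label{P:localize}
Let $\sigma$ be a pointed $\Gamma$-equivariant section with index $-nV$ at
$\theta$, and let $Z$ be a closed free $\Gamma$-manifold of dimension $3n$. Pull
$\sigma$ back to the product of its domain with $Z$, and pass to the quotient by
$\Gamma$. The mod 2 count of zeros of the resulting section is
$\pair{w_3(V)^n,[Z/\Gamma]}$.
\end{prop}
\begin{proof}
We may replace $\sigma$ by $f$. The pullback $f^*\tau_U$ of the equivariant Thom
class is supported on the compact set $f^{-1}(0)$. Integration along the fibers
of $(N\times Z)/\Gamma \to Z/\Gamma$ shows that the count is
$\pair{P,[Z/\Gamma]}$, where
\[
	P = \int_Nf^*\tau_U \in H^{3n}(B\Gamma).
\]
By the localization theorem for $\Gamma$ (see \cite{AP}), in the fraction field
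of $H^*(B\Gamma)$ we have
\[
	P = \int_{N^\Gamma}\frac{f^*\tau_U}{\mathrm{e}(\mathcal{N})}
	= \mathrm{e}(U/U^\Gamma)\int_{N^\Gamma}\frac{f^*\tau_{U^\Gamma}}{\mathrm{e}(\mathcal{N})}.
\]
Here $\mathcal{N}$ is the normal bundle of the fixed set, and $\mathrm{e}$ is
the equivariant mod 2 Euler class. The map $f : N^\Gamma \to U^\Gamma$ has the
single zero $\theta$, which is nondegenerate. Hence
$P = \mathrm{e}(U/U^\Gamma)/\mathrm{e}(\mathcal{N}_\theta)$, which equals
$w_3(V)^n$ by \eqref{E:kuranishi}.
\end{proof}

\subsection{Nilpotent sections}
The next proof uses a homological form of Hamm's connectivity theorem for links
\cite{Ham}. We include the short argument.

\begin{prop} \label{P:null}
Let $n \geq 1$. For $1 \leq i \leq e$, let $L_i$ be a line bundle of degree
$3n - 1 + 2\gamma_i$ on a connected closed Riemann surface of genus $\gamma_i$.
Let $\Gamma$ act by conjugation on
\[
	C_i = \{\xi \in \mathfrak{sl}(2,\C)\otimes H^0(L_i) : \xi \neq 0,\ \det\xi = 0\}.
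\]
There is a closed free $\Gamma$-manifold $Z$ of dimension $3n$, with
$\pair{w_3(V)^n,[Z/\Gamma]} = 1$, which admits a continuous equivariant map to
$C_1\times\dots\times C_e$.
\end{prop}
\begin{proof}
Fix $i$, and put $N = 3h^0(L_i)$ and $N' = h^0(L_i^2)$. By Riemann--Roch,
$N - N' = 3n + 1$. The cone $C_i\cup\{0\}$ is defined by $N'$ equations in
$\C^N$. Its complement is thus covered by $N'$ affine open sets, whose
intersections are also affine. By the Andreotti--Frankel theorem and
Mayer--Vietoris, the complement has no homology above degree $N + N' - 1$.
Alexander duality in $S^{2N-1}$ gives $\tilde H^j(C_i) = 0$ for
$j < N - N' - 1 = 3n$.

The same vanishing holds for $C = \prod_iC_i$. The Serre spectral sequence then
shows that $H^{3n}(B\Gamma)$ injects into $H^{3n}(C\times_\Gamma E\Gamma)$. So
$w_3(V)^n$ evaluates nontrivially on some homology class of
$C\times_\Gamma E\Gamma$. By Thom's theorem this class is represented by a map
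from a closed manifold. Let $Z$ be the pullback to this manifold of the covering
$C\times E\Gamma \to C\times_\Gamma E\Gamma$.
\end{proof}

\subsection{A Borsuk--Ulam theorem}
We use Carlsson's theorem \cite{Car} (the Segal conjecture) in the form given in
\cite{AHJM}. Let $G$ be a finite group, and let $\mathcal{I}$ be the
augmentation ideal of its Burnside ring. Let $Y$ be a based $G$-CW complex which
is nonequivariantly contractible. Then, for every $\alpha \in RO(G)$, the
inverse system of reduced equivariant stable cohomotopy groups
\begin{equation}
	\big\{\tilde\pi_G^\alpha(Y')/\mathcal{I}^q\,\tilde\pi_G^\alpha(Y')\big\},
	\label{E:segal}
\end{equation}
indexed by the finite subcomplexes $Y' \subset Y$ and by $q \geq 1$, is
pro-zero. The first step below is a stable version of the weak Borsuk--Ulam
theorem for $p$-groups \cite{Bar}.

\begin{prop} \label{P:segal}
For every $n$ there is an integer $\kappa(n) \geq 1$ such that no pointed
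$Q$-equivariant section has index bundle $(\kappa(n) + 1)W - nV$ over its zero
set.
\end{prop}
\begin{proof}
Apply \eqref{E:segal} to the contractible space $Y = \bigcup_jS^{jW}$, with
$\alpha = nV$. We obtain $j \geq 2$ such that the image of the restriction map
$\tilde\pi_Q^{nV}(S^{jW}) \to \tilde\pi_Q^{nV}(S^0)$ lies in
$\mathcal{I}\,\tilde\pi_Q^{nV}(S^0)$. Set $\kappa(n) = j - 1$.

Since $V^Q = W^Q = 0$, a stable $Q$-map $S^{jW} \to S^{nV}$ has an integer
degree on fixed points, and this degree is unchanged by restriction to $S^0$.
The number of fixed points of a finite $Q$-set is congruent mod 2 to its
cardinality. So elements of $\mathcal{I}$ have even fixed point degree, and the
same is therefore true of every stable $Q$-map $S^{jW} \to S^{nV}$.

Suppose $\sigma$ were a pointed section with index bundle $jW - nV$, and let
$f : N \to U$ be its reduction. After shrinking $N$, embed it equivariantly in a
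representation $U_1$. By \eqref{E:kuranishi} the normal bundle is stably trivial
along $f^{-1}(0)$. After enlarging $U_1$ and shrinking $N$ again, a tubular
neighborhood is equivariantly diffeomorphic to $N\times U_2$ for a
representation $U_2$, and $U_1 - U_2 - U = jW - nV$.

The map $f\times\mathrm{id} : N\times U_2 \to U\oplus U_2$ has compact zero set.
It therefore defines a Pontryagin--Thom map $S^{U_1} \to S^{U\oplus U_2}$, which
represents a stable $Q$-map $S^{jW} \to S^{nV}$. On fixed points, the origin has
the single regular preimage $(\theta,0)$. The fixed point degree is thus
$\pm1$, a contradiction.
\end{proof}

\end{document}
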